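# Finiteness of CM curves of genus two with everywhere good reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many curves of genus 2 over $\overline{\mathbb Q}$ have a Jacobian with complex multiplication and potentially good reduction at every finite place. There is no condition on the CM algebra, its real subalgebra, or the order. This proves a conjecture of Habegger and Pazuki and answers their stronger question.

## 1. Introduction

We say that a curve over $\overline{\mathbb Q}$ has *good reduction everywhere* if it has potentially good reduction at every finite place. A *CM curve* is one whose Jacobian, simple or not, is of CM type. Such a Jacobian always has good reduction everywhere. In genus 2, however, the curve may reduce to two elliptic curves meeting at a point.

**Previous results.** Habegger and Pazuki [HP] fixed a real quadratic field $F$. They proved that only finitely many genus 2 curves have good reduction everywhere and CM by the *maximal* order of a *cyclic* quartic field containing $F$. They conjectured the same for all orders containing $\mathcal O_F$. They also asked whether, without fixing $F$, the CM curves with good reduction everywhere are Zariski non-dense in $\mathcal A_2$, or even finite in number.

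Frey, Le Fourn and Lorenzo García [FLL] made the theorem of [HP] explicit under GRH, with the same restrictions. Mocz [Mo] proved a Northcott property for the Faltings height in a CM isogeny class. The papers [GL, LRR] bound the bad primes from above. In genus one, the analogous results say that singular moduli and their differences are not units [BHK, Li].

**New results.**

**Theorem A.** *Up to isomorphism, there are only finitely many CM curves of genus 2 over $\overline{\mathbb Q}$ with good reduction everywhere.*

Let $\mathfrak b(C)\ge0$ be the normalized logarithmic norm of the stable discriminant, defined in §2. It vanishes exactly when $C$ has good reduction everywhere. Let $h(A)$ denote the stable Faltings height.

**Theorem B.** *If $\operatorname{Jac}C$ is isogenous to the square of a CM elliptic curve, then $\mathfrak b(C)>0$.*

**Theorem C.** *There is an absolute constant $c_1$ such that every other CM curve $C$ of genus 2, with Jacobian $A$, satisfies*
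$$h(A)\le \mathfrak b(C)+c_1,\qquad \log|\operatorname{disc}\operatorname{End}A|\le 90\,\mathfrak b(C)+c_1 .$$
*For simple Jacobians the constant is effective.*

Only finitely many curves in Theorem C have bounded discriminant. Indeed, there are then finitely many orders, CM types, lattice classes and classes of principal polarizations, and Torelli's theorem applies. So Theorems B and C imply Theorem A.

**Method.** We start from the idea of Li, Yang and Ye [LYY]. They write a modular function as a Borcherds product, average it over a small CM cycle by Schofer's formula, and handle non-maximal orders through local Whittaker functions. We apply this to Igusa's form $\chi_{10}$. Together with Li's use of the positivity of higher Green functions [Li], it gives Theorem B.

For Theorem C we follow [HP] in comparing two expressions for the height. We use the observation of [FLL] that a sharp Liouville inequality narrowly suffices near the product locus. The main new step is a bound near the cusp that is uniform in the field and the order. It again comes from expressing an average over a CM orbit through the local densities of an arbitrary lattice.

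## 2. The height formula

Normalize Igusa's cusp form as $\chi_{10}=(\zeta-2+\zeta^{-1})q_1q_2+\cdots$. Its Fourier coefficients are integers. By the $q$-expansion principle [FC], it is a section of $\omega^{10}$ on $\mathcal A_2/\mathbb Z$ that vanishes on no fibre. Over $\mathbb C$ its zero set is the locus of products of elliptic curves. Taking closures, the same holds in every characteristic.

Let $C$ be a CM curve of genus 2 and $A=\operatorname{Jac}C$. Let $k$ be a large number field over which $A$ has good reduction everywhere. Then $\chi_{10}$ cuts out a nonzero ideal $\mathfrak I\subset\mathcal O_k$, supported exactly on the primes of bad stable reduction of $C$. Put
$$\mathfrak b=\mathfrak b(C)=\frac{\log \mathrm N\mathfrak I}{[k:\mathbb Q]}.$$

Write $\mathbb E$ and $\mathbb P$ for the mean and the proportion over all embeddings $k\to\mathbb C$. Normalize Faltings heights by $\|(2\pi i)^g dz_1\cdots dz_g\|^2=\det\operatorname{Im}\tau$, and put $h=h(A)$. Computing heights with the sections $\chi_{10}$ and $\Delta$ gives, for $A$ and for any CM elliptic curve $E$,
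$$10h=\mathfrak b-\mathbb E\log\big(|\chi_{10}|(\det\operatorname{Im}\tau)^5\big),\qquad 12h(E)=-\mathbb E\log\big(|\Delta|\,y(E)^6\big).\tag{1}$$
Here $y(E)$ is the imaginary part of the reduced period.

Take $\tau$ Siegel reduced. Let $y_1,y_2$ be the diagonal entries of $\operatorname{Im}\tau$, and put
$$x=|\tau_{12}|^2/\det\operatorname{Im}\tau>0.$$
We have $\det\operatorname{Im}\tau\ge\frac34y_1y_2\gg1$ and $|\chi_{10}(\tau)|\gg\min(1,|\tau_{12}|^2)e^{-2\pi(y_1+y_2)}$ [HP, §5]. Hence
$$10h\le\mathfrak b+2\pi\,\mathbb E(y_1+y_2)+\mathbb E\log^+(1/x)+O(1).\tag{2}$$

## 3. Proof of Theorem B

The notation introduced in this section is local to it.

Let $\mathcal L\subset H^2(A,\mathbb Z)$ be the orthogonal complement of the polarization, with quadratic form $Q(\lambda)=-\lambda^2/2$. Then $\mathcal L\cong II_{2,2}\oplus\langle2\rangle$, and its Shimura variety is $\mathcal A_2$. Write $\mathcal L'/\mathcal L=\{0,\nu\}$. The product locus is the special divisor of the vectors $\lambda\in\nu+\mathcal L$ with $Q(\lambda)=1/4$.

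Since $A$ has Picard number 4, its transcendental lattice $\mathcal N\subset\mathcal L$ is negative definite of rank 2. Let $\mathcal P=\mathcal L\cap\mathcal N^\perp$. By the main theorem of complex multiplication, the small CM cycle attached to $\mathcal N_{\mathbb Q}$ consists of the conjugates of $A$, with equal multiplicities.

Let $\mathcal E^+=\sum_{m\ge0,\mu}\kappa(m,\mu)q^m\mathfrak e_\mu$ be the holomorphic part of the central derivative of the incoherent weight one Eisenstein series of $\mathcal N$. We use the following results, valid for even lattices of signature $(n,2)$.

* Let $f$ be weakly holomorphic of weight $1-n/2-2j$ for the dual Weil representation, with $j$-th regularized theta lift $\Phi^j(f)$. On a small CM cycle disjoint from its singularities,
$$\mathbb E\,\Phi^j(f)=\operatorname{CT}\langle f,[\theta_{\mathcal P},\mathcal E^+]_j\rangle ,\tag{3}$$
where $[\ ,\ ]_j$ is the Rankin–Cohen bracket. See [Sc, BY] for $j=0$ and [BEY, §5] in general.
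* We have $\Phi^0(f)=-4\log|\Psi_f|-c_f(0,0)\big(\log|Q(\operatorname{Im}z)|+c_0\big)$, where $\Psi_f$ is the Borcherds product and $c_0$ is an absolute constant [Bo, Theorem 13.3].

**Step 1: the constant term.** By [SM], the unpolarized surface $A$ is a product $E\times E'$. The pair $(E,E')$ is a small CM point for the lattice $H^1(E)\otimes H^1(E')\cong II_{2,2}$, with the same $\mathcal N$. The constant form $f=24$ has Borcherds product $\Delta(\tau)\Delta(\tau')$. So (1) and (3) give
$$\kappa(0,0)=2h(E)+2h(E')-c_0=2h-c_0 .$$

**Step 2: a formula for $\mathfrak b$.** The weak Jacobi forms $\phi_{0,1}$ and $\phi_{-2,1}$ give forms for $\mathcal L$ of weights $-1/2$ and $-5/2$:
$$f_0=q^{-1/4}\mathfrak e_\nu+10\,\mathfrak e_0+\cdots,\qquad f_1=q^{-1/4}\mathfrak e_\nu-2\,\mathfrak e_0+\cdots .$$
One has $\Psi_{f_0}^2=\chi_{10}$ [GN]. By (1), the left side of (3) for $f_0$ is $20h-2\mathfrak b-10c_0$. On the right side, the constant term of $f_0$ contributes $10\kappa(0,0)$. Step 1 therefore gives
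$$\mathfrak b=-\frac12\sum_{\substack{\lambda\in\mathcal P',\ \mu\in\mathcal N'/\mathcal N\\ \lambda+\mu\in\nu+\mathcal L,\ Q(\lambda)\le1/4}}\kappa\big(\tfrac14-Q(\lambda),\mu\big).\tag{4}$$
The coefficient $\kappa(0,0)$ does not occur in (4), because $A$ is not on the product locus.

**Step 3: there is no cancellation.** Let $(m,\mu)\ne(0,0)$. Then $\kappa(m,\mu)$ is a negative multiple of the derivative at $s=0$ of $\prod_pW_p(s)$, and this product vanishes at $s=0$ ([KY], [LYY, §3.2]). Here, with $\psi_p$ the standard additive character,
$$\begin{aligned}W_p(s)&=\int_{\mathbb Q_p}\int_{\mu+\mathcal N_p}\psi_p\big(b(Q(w)-m)\big)\max(1,|b|_p)^{-s}\,dw\,db\\&=(1-p^{-s})\sum_{i\ge0}p^{i(1-s)}\operatorname{vol}\{w\in\mu+\mathcal N_p:Q(w)-m\in p^i\mathbb Z_p\}.\end{aligned}$$
So $W_p(s)\ge0$ for $s>0$.

Let $\varepsilon$ be the odd quadratic character of $\mathcal N$. Outside a finite set $S$, the product continues to $1/L^S(s+1,\varepsilon)$ if $m>0$, and to $L^S(s,\varepsilon)/L^S(s+1,\varepsilon)$ if $m=0$. Both are positive for small $s>0$. Hence $\kappa(m,\mu)\le0$.

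**Step 4: some term is nonzero.** By [BEY, §4], $\Phi^1(f_1)$ is a nonzero constant times the higher Green function
$$\sum_{\lambda\in\nu+\mathcal L,\ Q(\lambda)=1/4}t_\lambda^{5/2}\,{}_2F_1\big(\tfrac52,2;\tfrac92;t_\lambda\big),\qquad t_\lambda=\frac1{4Q(\lambda_{z^\perp})}\in(0,1).$$
This function is strictly positive, so the right side of (3) for $f_1$ is nonzero. The bracket $[\theta_{\mathcal P},\mathcal E^+]_1$ has no constant term. Therefore that right side is a linear combination of the coefficients occurring in (4), and one of them is nonzero. By Step 3, $\mathfrak b>0$. ∎

## 4. Heights for arbitrary orders

From now on $C$ is as in Theorem C. Then $K=\operatorname{End}^0A$ is either a non-biquadratic quartic CM field or a product $K_1\times K_2$ of distinct imaginary quadratic fields. In both cases the four CM types of $K$ are Galois conjugate.

Let $F\subset K$ be the subalgebra fixed by complex conjugation. Let $d_K,d_F$ be the absolute values of the discriminants. Put
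$$\mathcal O=\operatorname{End}A,\quad D=|\operatorname{disc}\mathcal O|,\quad L(s)=\zeta_K(s)/\zeta_F(s)=L(s,\chi),\quad\mathfrak f=d_K/d_F .$$
We may assume that $D$ is large. Implied constants are absolute unless indicated, $o(1)$ refers to $D\to\infty$, and $c$ denotes varying positive absolute constants.

Each conjugate of $A$ is $K_{\mathbb R}/\Lambda$ for a lattice $\Lambda\subset K$ with multiplier ring $\mathcal O$. Let $\{\phi_1,\phi_2\}$ be its CM type. Choose coordinates $u_i=r_i\phi_i(u)$, with $r_i>0$, in which the Riemann form and its norm are
$$\psi(u,v)=\operatorname{Im}(\bar u_1v_1+\bar u_2v_2),\qquad|u|^2=|u_1|^2+|u_2|^2 .$$
The lattice $\Lambda$ is self-dual for $\psi$ and has covolume 1.

### 4.1 A lattice invariant

The quartic form
$$P=(\phi_1\wedge\phi_2)(\phi_1\wedge\bar\phi_2)(\bar\phi_1\wedge\phi_2)(\bar\phi_1\wedge\bar\phi_2)$$
on $\bigwedge^2_{\mathbb Q}K$ is Galois invariant, hence rational. For a lattice $\Gamma\subset K$, let $\gamma(\Gamma)\in\mathbb Q_{>0}$ be the content of $P$ on $\bigwedge^2\Gamma$. Put
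$$H(\Gamma)=\operatorname{disc}\Gamma/\gamma(\Gamma).$$

**Lemma 1.** *We have $H(\mathfrak a)=\mathfrak f$ for every fractional $\mathcal O_K$-ideal $\mathfrak a$. Moreover $H(\Lambda)\ge\mathfrak f$ and $D\le H(\Lambda)^{10}$.*

*Proof.* Extend scalars to the integers of a splitting field of $K$. For a CM type $\Phi$, let $\pi_\Phi$ be the projection onto its two eigenlines. By Gauss's lemma, $\gamma(\Gamma)$ is the product of the determinant ideals of the four lattices $\pi_\Phi\Gamma$.

Thus $H(\Gamma)$ is the product of the two index ideals $[\pi_\Phi\Gamma\oplus\pi_{\bar\Phi}\Gamma:\Gamma]$, for $\Phi=\{\phi_1,\phi_2\}$ and $\Phi=\{\phi_1,\bar\phi_2\}$. In particular it is a positive integer. Each projection onto an eigenline is a product of two projections $\pi_\Phi$, one from each conjugate pair. So $H(\Gamma)$ clears its denominator, and therefore $H(\Gamma)\mathcal O_K\Gamma\subset\Gamma$.

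The $p$-part of $H$ is unchanged when $\Gamma_p$ is multiplied by an element of $K_p^\times$. Hence $H(\mathfrak a)=H(\mathcal O_K)$. After an unramified extension of $\mathbb Z_p$, the ring $\mathcal O_K$ has a single generator $\theta$. Then $\gamma(\mathcal O_K)$ is locally the product of the four differences $\phi\theta-\phi'\theta$, over the CM types $\{\phi,\phi'\}$. Also $(\theta-\bar\theta)^2$ generates the discriminant of $K/F$. Hence $d_K=\gamma(\mathcal O_K)^2\cdot d_K/d_F^2$, which gives $H(\mathcal O_K)=\mathfrak f$.

Since $\pi_\Phi(\Gamma+\Gamma')=\pi_\Phi\Gamma+\pi_\Phi\Gamma'$ and $\pi_\Phi(\Gamma\cap\Gamma')\subset\pi_\Phi\Gamma\cap\pi_\Phi\Gamma'$, we have
$$H(\Gamma+\Gamma')\,H(\Gamma\cap\Gamma')\le H(\Gamma)\,H(\Gamma').$$
(This is an analogue of Rémond's parallelogram inequality for Faltings heights.) So the lattices minimizing $H$ are stable under sums and under $K^\times$. One of them is therefore an $\mathcal O_K$-ideal, and the minimum is $\mathfrak f$.

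Finally, $D=[\mathcal O_K:\mathcal O]^2d_K\le H(\Lambda)^8\mathfrak f^2\le H(\Lambda)^{10}$. ∎

**Lemma 2.** *We have $x(1+x)\ge16/H(\Lambda)$.*

*Proof.* Let $a,b\in\Lambda$ correspond to the first columns of the identity matrix and of $\tau$. Put $t_i=\operatorname{Im}\bar a_ib_i$. Direct calculation gives
$$t_1+t_2=1,\qquad|a_1b_2-a_2b_1|^2=x,\qquad|a_1\bar b_2-\bar a_2b_1|^2=x+4t_1t_2\le x+1.\tag{5}$$
Covolume 1 means $(r_1r_2)^4\operatorname{disc}\Lambda=16$. So $|P(a\wedge b)|\le\frac1{16}x(1+x)\operatorname{disc}\Lambda$.

The four factors of $P(a\wedge b)$ are conjugate up to sign, and $x\ne0$. Hence $P(a\wedge b)$ is a nonzero integer multiple of $\gamma(\Lambda)$. ∎

### 4.2 The height

Put $s_0=1+1/\log D$. The Euler product gives $L(s_0)\gg(\log D)^{-2}$.

**Proposition 3.** *For every conjugate of $A$,*
$$\log H(\Lambda)\le4\sqrt5\,h+O(\log\log D).$$
*Moreover $L(s_0)/L(1)\ll h/\log D$. In particular $1/L(1)\ll h\log D$.*

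*Proof.* Let $\Lambda_0=\mathcal O_K\Lambda$, and let $A\to A_0$ be the corresponding isogeny. Its degree involves only primes dividing $D$. Faltings's isogeny formula for the dual isogeny gives
$$h=h(A_0^\vee)+\tfrac12\log[\Lambda_0:\Lambda]-\frac{\log[\omega_{A_0^\vee}:\omega_{A^\vee}]}{[k:\mathbb Q]},$$
where $\omega$ now denotes the rank two $\mathcal O_k$-module of invariant differentials.

Fix an embedding $k\to\mathbb C_p$. By a theorem of Fargues ([Fa, II.1], see also [PS, §1]), the cokernel of the Hodge–Tate map
$$T_pA\otimes\mathcal O_{\mathbb C_p}\to\omega_{A^\vee}\otimes\mathcal O_{\mathbb C_p}$$
is killed by every element of valuation at least $2/(p-1)$. The same holds for $A_0$. After inverting $p$, the map is a $K$-equivariant surjection, so it is identified with $\pi_\Phi$ for some CM type $\Phi$.

Hence the local index of $\omega_{A^\vee}$ in $\omega_{A_0^\vee}$ has the same valuation as $[\pi_\Phi\Lambda_0:\pi_\Phi\Lambda]$, up to $O(1/p)$. As the embedding varies, the four types occur equally often. Since $\sum_{p\mid D}(\log p)/p\ll\log\log D$, we obtain
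$$h=h(A_0^\vee)+\tfrac14\log\big(H(\Lambda)/\mathfrak f\big)+O(\log\log D).\tag{6}$$

Let $\ell(s)$ be the logarithmic derivative of $\mathfrak f^{s/2}\Gamma_{\mathbb R}(s+1)^2L(s)$. For real $s$ we have $\ell(s)=\sum_\varrho\operatorname{Re}(s-\varrho)^{-1}$, summed over the nontrivial zeros.

The surface $A_0^\vee$ has CM by $\mathcal O_K$, and all CM types are conjugate. So the averaged Colmez formula [AGHM, YZ] gives $h(A_0^\vee)=\frac12\ell(1)+O(1)$. For $K=K_1\times K_2$ this is the Chowla–Selberg formula.

We bound $\ell(1)$ from below by Stechkin's device. Write $\varrho(1-\varrho)=\alpha+i\beta$; then $\alpha>0$ and $\beta^2\le\alpha$. The zeros $\varrho$ and $1-\varrho$ together contribute
$$\operatorname{Re}\frac{2s-1}{s(s-1)+\alpha+i\beta}$$
to $\ell(s)$. This is at least $1/(1+\alpha)$ at $s=1$, and at most $\sqrt5/(1+\alpha)$ at $s=\varphi=(1+\sqrt5)/2$. Thus
$$\sqrt5\,\ell(1)\ge\ell(\varphi)=\tfrac12\log\mathfrak f+O(1).$$
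With (6) and $H(\Lambda)\ge\mathfrak f$, this proves the first claim. It also shows that $\log D\ll h$ and $\ell(1)\ll h$.

By [St, Lemma 3], applied to $K$ or to the field $K_1K_2$, at most one zero $\varrho_0$ of $L$ lies within $c/\log D$ of 1, and it is real. For $1\le s\le s_0$, every other zero satisfies $\operatorname{Re}(s-\varrho)^{-1}\ll\operatorname{Re}(s_0-\varrho)^{-1}$. So these zeros contribute $O(\ell(s_0))=O(\log D)$ to $\ell(s)$. Also $(1-\varrho_0)^{-1}\le\ell(1)$. Integrating $\ell$ over $[1,s_0]$ gives
$$L(s_0)/L(1)\ll1+\ell(1)/\log D\ll h/\log D .\qquad∎$$

Combining these three results, every conjugate satisfies
$$\log^+(1/x)\le(4\sqrt5+o(1))h,\qquad\text{and}\qquad\log D\le(40\sqrt5+o(1))h.\tag{7}$$
Since $4\sqrt5<10$, the main remaining task in (2) is to bound $\mathbb E(y_1+y_2)$. We do this by counting short vectors.

## 5. Local densities

Let $\mathfrak t=\{X\in\mathcal O:\bar X=-X\}$, with norm $|X|^2=|\phi_1X|^2+|\phi_2X|^2$. It has rank 2 and covolume $V\ll D^{1/2}$, because $2\mathcal O\subset(\mathcal O\cap F)\oplus\mathfrak t$.

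Give $M=\operatorname{Hom}(\mathfrak t,\mathbb Z)$ the dual norm. An orientation of $\mathfrak t$ gives an isomorphism $M\to\mathfrak t$, $m\mapsto X_m$, with $m(X_m)=0$ and $|X_m|=V|m|$. Call $m$ *regular* if $X_m\in K^\times$.

For $X\in\mathfrak t$, the form $B_X(u,v)=\psi(Xu,v)$ is symmetric. Its elementary divisors are those of $X$ acting on $\Lambda$. In particular $X\mapsto B_X$ is injective modulo every prime. Define
$$q:\Lambda\to M,\qquad q(u)(X)=B_X(u,u).$$
In orthonormal coordinates $q(u)=\pm(|u_1|^2,|u_2|^2)$. Hence $|q(u)|\le|u|^2$, and $q(u)$ is regular exactly when $u\in K^\times$.

Let $\sigma_p$ be the density on $M_p$ of the push-forward under $q$ of Haar measure on $\Lambda_p$, where both lattices have volume 1. It is locally constant at regular points. Put $\rho(m)=\prod_pL_p(1)\sigma_p(m)$.

### 5.1 The mass formula

Let $T$ be the torus $\{t\in K^\times:t\bar t=1\}$. The group $T(\mathbb A_f)$ acts on polarized CM surfaces by $\Lambda\mapsto t\Lambda$.

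The type norm followed by the reflex norm sends an idele $a$ of $K$ to $\mathrm N_{K/\mathbb Q}(a)\,a/\bar a$. Rational ideles act trivially on principally polarized surfaces. By Hilbert 90 and the main theorem of complex multiplication, the conjugates of $A$, with their $K$-action, therefore form a union of $T(\mathbb A_f)$-orbits. So it suffices to bound the mean $\mathbb E_T$ over each orbit.

For regular $m\in M$ we have the Siegel–Weil bound
$$\mathbb E_T\,\#\{u\in t\Lambda:q(u)=m\}\ll\frac{\rho(m)}{V\,L(1)}.\tag{8}$$
Indeed, $T$ acts simply transitively on the fibre $q^{-1}(m)$. If the fibre has no rational point, there is nothing to prove. Otherwise unfold the integral over $T(\mathbb Q)\backslash T(\mathbb A)$, using the gauge form $du/dq$. The Tamagawa measure has convergence factors $L_p(1)$, global factor $L(1)^{-1}$, and total mass 2 or 4. The local integrals are $\sigma_p(m)$ at $p$ and $\pi^2/V$ at infinity.

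Let $S$ be the set of primes dividing $2D$. For $p\notin S$, the map $q$ is isomorphic to the norm $\mathcal O_{K,p}\to\mathcal O_{F,p}$. So a regular $m$ determines an ideal $\mathfrak n(m)\subset\mathcal O_F$ prime to $S$, with $\mathrm N\mathfrak n(m)^2$ dividing $\det X_m$, and
$$\prod_{p\notin S}L_p(1)\sigma_p(m)=\sum_{\mathfrak d\mid\mathfrak n(m)}\chi(\mathfrak d).\tag{9}$$

### 5.2 The primes in $S$

Write $v=v_p$. We repeatedly use the following fact.

**(F)** Let $f$ be a primitive binary form of degree $n$ over $\mathbb Z_p$. Then $\{v(f)\ge e\}$ is covered by $n$ sublattices of index at least $p^{e/n}$. Within each of them, the primitive vectors of $\mathbb Z_p^2$ are proportional modulo $p^{\lceil e/n\rceil}$.

To see this, factor $f$ over $\overline{\mathbb Z}_p$ into primitive linear forms $l$, and take the lattices $\{v(l)\ge e/n\}$.

**Lemma 4.** *There is a primitive binary form $\Pi_p$ on $M_p$, of degree at most 4 and vanishing at non-regular points, with the following properties. Put $e_p(m)=v(2\Pi_p(m))$.*

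*(a) If $e=e_p(m)<\infty$, then $\sigma_p$ and $e_p$ are constant on $m+p^{2e+1}M_p$.*

*(b) For odd $p$ there is a function $g_p(m)=1+\sum_f\big(\frac{f(m)}p\big)\ge0$, where $f$ runs over at most three squarefree forms of degree 1 or 2 over $\mathbb F_p$, such that*
$$\sigma_p(m)=(1+O(1/p))\,g_p(m)\quad\text{if }e_p(m)=0.$$
*Moreover $\int_{e_p>0}\sigma_p=O(1/p)$.*

*Proof.* Let $\mathbb Z_p[\omega']\subset F_p$ be the multiplier ring of $\mathfrak t_p$. Then $(\mathcal O\cap F)_p=\mathbb Z_p[\omega]$, with $\omega=p^r\omega'$ for some $r\ge0$. The element $\omega'$ does not act as a scalar on $M/pM$. So the quadratic form $n(m)=\det(m,\omega'm)$ is primitive. It vanishes at non-regular points.

Let $I_u\subset M_p$ be the image of the map $w\mapsto(X\mapsto B_X(u,w))$ on $\Lambda_p$. The derivative of $q$ at $u$ has image $2I_u$. We construct $\Pi_p$ so that
$$I_u\supset\Pi_p(m)M_p\quad\text{for }m=q(u).\tag{10}$$
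The module $I_u$ contains $m$ and $\omega m$, hence it contains $p^rn(m)M_p$. If $r=0$, take $\Pi_p=n$.

Suppose $r>0$. The alternating form $\psi(\omega u,w)$ is nonzero modulo $p$, so it has rank at least 2 modulo $p$. Hence $\Lambda_p$ has a basis whose last two vectors lie in $\omega\Lambda_p$. Since $B_X(\omega u,w)=p^rB_{\omega'X}(u,w)$, each $B_X$ reduces modulo $p^r$ to its upper left $2\times2$ block $B_X'$.

The quadratic form $\delta(m)=\det B'_{X_m}$ is primitive, because the conic of singular symmetric $2\times2$ matrices contains no line. Let $u'$ be the first two coordinates of $u$, and let $X_1,X_2$ be a basis of $\mathfrak t_p$. Direct calculation gives
$$\delta(m)\equiv-\det(B'_{X_1}u',B'_{X_2}u')^2\pmod{p^r}.$$
The determinant on the right is congruent to a minor of the map defining $I_u$. So $I_u\supset\delta(m)M_p$ if $v(\delta(m))<r$. Otherwise $I_u\supset p^rn(m)M_p\supset\delta(m)n(m)M_p$. Thus $\Pi_p=\delta n$ satisfies (10).

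(a) The claim about $e_p$ is clear. If $q(u)\equiv m\pmod{p^{2e+1}}$, then $2I_u\supset p^eM_p$ by (10). By Hensel's lemma, $q$ pushes the measure on $u+p^{e+1}\Lambda_p$ to a uniform measure on $q(u)+2p^{e+1}I_u$. This set is a union of classes modulo $p^{2e+1}$, which proves (a).

(b) By (a), we may compute $\sigma_p(m)$ modulo $p$. We claim that $q$ modulo $p$ is induced by a quadratic form over a two-dimensional $\mathbb F_p$-algebra $R$, with values in $R\cong M/pM$, and that $m$ is a unit.

If $r=0$, take $R=\mathbb F_p[\omega]$. If $r>0$, then $q$ modulo $p$ is a pair of independent binary quadratic forms. Up to linear changes in source and target there are three such pairs. They are the squaring maps of $\mathbb F_p\times\mathbb F_p$, $\mathbb F_{p^2}$ and $\mathbb F_p[\epsilon]/(\epsilon^2)$. In each case $\delta$ is proportional to the norm form. This proves the claim.

The density at a unit is a product over the residue fields of $R$. Over each residue field the form is nonzero, since $X\mapsto B_X$ is injective modulo $p$. If it has rank at least 2, the factor is $1+O(1/p)$. If it has rank 1, the factor is $1\pm$ the quadratic character of $m$. That character is the Legendre symbol of a linear form or of an irreducible quadratic form. If there are two residue fields, the two linear forms are independent. Multiplying out gives $g_p$.

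Each symbol $\big(\frac fp\big)$ has mean zero, $g_p\le4$, and $\{e_p>0\}$ has measure at most $4/p$. So $\int_{e_p=0}\sigma_p=1+O(1/p)$. The last claim follows since $\int\sigma_p=1$. ∎

**Lemma 5.** *For regular $m$, write $X_m=p^jX$ with $X$ primitive in $\mathfrak t_p$. Let $1,p^a,p^{a'},p^{a''}$ be the elementary divisors of $X$, in increasing order.*

*(a) $\sigma_p(m)\ll(1+a')\,p^{j+a/2}$.*

*(b) The $m$ with given $(j,a)$ and $\sigma_p(m)\ne0$ lie in at most two sublattices of $M_p$, each of index at least $p^{\frac32(j+a/2)}$.*

*Proof.* (a) The density is invariant under multiplication by squares of units. The orbit of $m$ under these lies on the line $\{m':m'(X)=0\}$ and has one-dimensional measure $\gg p^{-j}$. So for large $n$,
$$p^{-j}\sigma_p(m)\ll p^n\operatorname{vol}\{u:p^n\mid B_X(u,u)\}.$$
Expand the right side in additive characters modulo $p^n$. A character of conductor $p^i$ gives a Gauss integral of size
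$$O\big(p^{-(i+(i-a)^++(i-a')^+)/2}\big).$$
There are at most $p^i$ such characters. The total is therefore $\ll p^{a/2}\sum_ip^{-(i-a')^+/2}\ll(1+a')p^{a/2}$.

(b) For $a=0$, take $p^jM_p$. Now let $a>0$ and fix one such $m=q(u)$. Choose a basis of $\Lambda_p$ and a basis $X,X'$ of $\mathfrak t_p$ such that
$$B_X\equiv\operatorname{diag}(\epsilon,0,0,0)\pmod{p^a},\qquad B_{X'}=\begin{pmatrix}0&w^{\mathsf T}\\w&B'\end{pmatrix},$$
with $\epsilon$ a unit. Among the $2\times2$ minors of $B_{sX+tX'}$ are, modulo $p^a$, the entries of
$$\epsilon st\,B'-t^2ww^{\mathsf T}.$$
One of these is a primitive form in $(s,t)$, because $B_{X'}\not\equiv0\pmod p$. By (F), the primitive elements of $\mathfrak t_p$ with invariant $a$ lie in at most two projective classes modulo $p^{\lceil a/2\rceil}$.

Suppose $j<a/2$. Since $B_X(u,u)=0$, the first coordinate of $u$ has valuation at least $a/2$. Since $v(B_{X'}(u,u))=j$, some entry of $B'$ has valuation at most $j$. If $X+tX'$ has invariant $a$ and $v(t)\ge a/2$, then $tB'\equiv0\pmod{p^a}$, so $v(t)\ge a-j$.

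In all cases, each class that occurs gives a lattice of index $p^{2j+l}$, where $l\ge\max(a/2,a-j)\ge\frac34a-\frac12j$. ∎

## 6. Short vectors

For each conjugate put
$$\eta=\max\{|u|^{-2}:u\in\Lambda\cap K^\times\}.$$
Let $Q=D^{1/50000}$.

If $X\in\mathfrak t\cap K^\times$, then $X^2\notin\mathbb Q$, since $K$ has no imaginary quadratic subfield containing $1_K$. So $X$ has four distinct eigenvalues, and $D\le|\operatorname{disc}\mathbb Z[X]|\le(2|X|)^{12}$. Thus
$$|X|\ge Q^{100}\qquad(X\in\mathfrak t\cap K^\times).\tag{11}$$

**Proposition 6.** *Suppose that $|X|\ge Q^{100}$ for every nonzero $X\in\mathfrak t$. Then $\mathbb E\,\eta\ll\sqrt h+hD^{-c}$. In particular $\mathbb E\,\eta=o(h)$.*

An *$S$-integer* will mean a positive integer composed of primes in $S$. We use three standard estimates:

* $O(1)^{|S|}=D^{o(1)}$;
* $\prod_{p\in S}(1+O(1/p))\le(\log\log D)^{O(1)}$;
* there are $D^{o(1)}$ $S$-integers up to $D^{O(1)}$.

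Put $G(m)=\prod_{p\in S}p^{e_p(m)}$, which may be infinite. Call a regular $m$ with $|m|\le1$ *exceptional* if $|m|\le Q^{-50}$ or $G(m)>Q$.

### 6.1 Exceptional vectors

**Lemma 7.** $\displaystyle\sum_{m\text{ exceptional}}\rho(m)/|m|\ll VD^{-c}$.

*Proof.* Put $W(m)=\prod_{p\in S}p^{j_p+a_p/2}$, with $j_p,a_p$ as in Lemma 5. For regular $m$ with $|m|\le1$ we have $0<\det X_m\le|X_m|^4\ll D^2$. So (9), Lemma 5(a) and the divisor bound give $\rho(m)\le D^{o(1)}W(m)$.

First consider a single line $\mathbb Zm_0$, with $m_0$ primitive and regular, and put $X=X_{m_0}$. The integer $\prod p^{3a_p}$ divides $\det X\le|X|^4$. Hence $W(nm_0)\le n_S|X|^{2/3}$, where $n_S$ is the $S$-part of $n$. Also $\sum_{n\le D}n_S/n=D^{o(1)}$. So the line contributes at most
$$D^{o(1)}V|X|^{-1/3}\le VQ^{-33}.\tag{12}$$

Now fix the data $(j_p,a_p)_{p\in S}$, and hence $W$. There are $D^{o(1)}$ choices. By Lemma 5(b), the corresponding $m$ with $\rho(m)\ne0$ lie in $D^{o(1)}$ sublattices of index at least $W^{3/2}$.

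If $G(m)>Q$, then $G(m)$ has a divisor $G'$ with $Q<G'\le2QD$. There are $D^{o(1)}$ choices of $G'$. By (F), these $m$ lie in $D^{o(1)}$ sublattices of index $\gg Q^{1/4}$. Using the better of the two coverings, we may assume for these $m$ that the index is
$$\gg\max(W^{3/2},Q^{1/4})\ge WQ^{1/12}.$$

In a sublattice of index $I$, the number of vectors with $|m|\le R$ off the line of a shortest vector is $O(VR^2/I)$. So over these vectors $\sum1/|m|\ll VR/I$. Take $R=Q^{-50}$ for the first kind of exceptional vector, and $R=1$ for the second. The total contribution is at most $D^{o(1)}V(Q^{-50}+Q^{-1/12})$. The $D^{o(1)}$ omitted lines are covered by (12). ∎

### 6.2 A character sum

Let $X_1,X_2$ be a reduced basis of $\mathfrak t$. For $1\le Y\le Q^{50}$ put
$$\mathcal B=\{m\in M:|m(X_i)|\le|X_i|/Y,\ i=1,2\}.$$
This box contains all $m$ with $|m|\le1/Y$. Its sides are at least $Q^{50}$, it has $O(V/Y^2)$ points, and $|m|\ll1$ on it.

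**Lemma 8.** *Let $r>1$ be an odd squarefree divisor of $D$ with all prime factors at most $Q$. Let $\theta(m)=\prod_{p\mid r}\big(\frac{f_p(m)}p\big)$, with each $f_p$ a squarefree form of degree 1 or 2 over $\mathbb F_p$. Let $n\le Q^6$ be prime to $r$. Then the mean of $\theta$ over any class modulo $nM$ in $\mathcal B$ is $O(D^{-c})$.*

*Proof.* We use the $q$-analogue of van der Corput's method, due to Heath-Brown and Graham–Ringrose.

Factor $r=r_0r_1\cdots r_l$ with $1\le l\ll1$ and all $r_i\le Q^2$. We can arrange that either $r_0>Q$, or $l=1$ and $r_1=1$. Replace $m$ by $m+n\sum_{i=1}^lr_ih_i$ and average over $h_i\in\{1,\dots,r_0\}^2$. This changes the mean by $O(Q^{-40})$.

For fixed $m$ and $i\ge1$, the $r_i$-part of $\theta$ does not depend on $h_i$. Apply Cauchy–Schwarz once for each such $i$. The $2^l$-th power of the average over the $h_i$ is then at most $\prod_{p\mid r_0}U_p$, where
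$$U_p=\operatorname*{mean}_{m,h_1,\dots,h_l\in\mathbb F_p^2}\ \prod_{\epsilon\in\{0,1\}^l}\left(\frac{f_p(m+\sum\epsilon_ih_i)}p\right).$$

If $l=1$, then $U_p=0$. In general, outside a proportion $O(1/p)$ of the tuples $(h_i)$, the product of the translates of $f_p$ is squarefree. Weil's bound, applied on parallel lines in a general direction, then gives $U_p\ll p^{-1/2}$. So if $r_0>Q$, the product of the $U_p$ is at most $D^{o(1)}Q^{-1/2}$. ∎

### 6.3 The remaining vectors

**Lemma 9.** *For $1\le Y\le Q^{50}$,*
$$\sum_{|m|\le1/Y,\ G(m)\le Q}\rho(m)\ll VY^{-2}L(s_0)\log D .$$

*Proof.* For an even $S$-integer $G\le Q$, define
$$w_G(m)=\prod_{p\mid G}\sigma_p(m)\mathbf 1_{e_p(m)=v_p(G)}\prod_{\substack{p\in S,\ p\nmid G\\p\le Q}}g_p(m),\qquad\nu_G=\prod_{p\mid G}\int_{e_p=v_p(G)}\sigma_p .$$
Let $w=\sum_Gw_G$ and $\nu=\sum_G\nu_G$. The function $w$ is nonnegative and vanishes at non-regular points. Only $O(1)$ primes of $S$ exceed $Q$. So Lemma 4(b) gives
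$$\nu\le(\log\log D)^{O(1)},\qquad\prod_{p\in S}L_p(1)\sigma_p(m)\le(\log\log D)^{O(1)}w(m)\quad\text{if }G(m)\le Q.\tag{13}$$

Let $\mathfrak d$ be an ideal prime to $S$ with $\mathrm N\mathfrak d\le Q^3$. By Lemma 4(a), the first factor of $w_G$ is periodic modulo $G^3$. Split $\mathcal B$ into classes modulo $G^3\,\mathrm N\mathfrak d$. Expand $\prod g_p$ into $1$ and at most $4^{|S|}$ products of symbols, and apply Lemma 8 to each product. This gives
$$\sum_{m\in\mathcal B,\ \mathfrak d\mid\mathfrak n(m)}w(m)=\frac{\nu\,\#\mathcal B}{\mathrm N\mathfrak d}\big(1+O(D^{-c})\big).\tag{14}$$

We now majorize (9) by a short divisor sum, in the manner of Erdős and Landreau. Put $z=D^{4/\log\log D}$. Let $\sum'$ run over the ideals prime to $S$ whose prime factors have norm at most $z$. Let $\operatorname{d}(\cdot)$ count ideal divisors.

For regular $m\in\mathcal B$ we have $\mathrm N\mathfrak n(m)\le D^2$. So $\mathfrak n(m)$ has at most $\frac12\log\log D$ prime factors of norm above $z$, counted with multiplicity. They contribute a factor at most $(\log D)^{1/2}$ to (9).

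Let $\mathfrak n_0$ be the remaining part of $\mathfrak n(m)$. If $\mathrm N\mathfrak n_0>Q$, then $\mathfrak n_0$ is a product of at most $J=10^5$ ideals with norms in $(Q,Q^3]$. One of these ideals, say $\mathfrak d$, satisfies $\operatorname{d}(\mathfrak n_0)\le\operatorname{d}(\mathfrak d)^J$. Hence in all cases
$$0\le\sum_{\mathfrak d\mid\mathfrak n(m)}\chi(\mathfrak d)\le(\log D)^{1/2}\Bigg(\sideset{}{'}\sum_{\substack{\mathfrak d\mid\mathfrak n(m)\\\mathrm N\mathfrak d\le Q}}\chi(\mathfrak d)+\sideset{}{'}\sum_{\substack{\mathfrak d\mid\mathfrak n(m)\\Q<\mathrm N\mathfrak d\le Q^3}}\operatorname{d}(\mathfrak d)^J\Bigg).\tag{15}$$

We have $\sum'\operatorname{d}(\mathfrak d)^J/\mathrm N\mathfrak d\le(\log D)^{O(1)}$. Rankin's trick with exponent $B/\log z$ gives
$$\sideset{}{'}\sum_{\mathrm N\mathfrak d>Q}\frac{\operatorname{d}(\mathfrak d)^J}{\mathrm N\mathfrak d}\ll_BQ^{-B/\log z}(\log D)^{O(1)},$$
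where the exponent $O(1)$ is independent of $B$. For a large constant $B$, this is $O((\log D)^{-2})$.

Multiply (15) by $w(m)$, sum over $\mathcal B$, and use (14). The result is
$$\ll(\log D)^{1/2}\,\nu\,\#\mathcal B\,\Bigg(\prod_{\mathrm N\mathfrak p\le z,\ \mathfrak p\nmid 2D}\Big(1-\frac{\chi(\mathfrak p)}{\mathrm N\mathfrak p}\Big)^{-1}+(\log D)^{-2}\Bigg).$$
By Mertens's estimates, the bracket is at most $(\log\log D)^{O(1)}L(s_0)$. Together with (13), this proves the lemma. ∎

*Proof of Proposition 6.* Let $\eta_0$ be defined like $\eta$, but using only the $u$ with $|u|\le1$ and $q(u)$ not exceptional. Put $\eta_0=0$ if there are none. Then
$$\eta\le1+\eta_0+\sum_{q(u)\text{ exceptional}}|q(u)|^{-1}.$$
By (8), Lemma 7 and Proposition 3, the last sum has mean $O(hD^{-c})$.

By (8), Lemma 9 and Proposition 3, we have $\mathbb P(\eta_0\ge Y)\ll h/Y^2$ for $1\le Y\le Q^{50}$. Also $\eta_0<Q^{50}$ always. Hence
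$$\mathbb E\,\eta_0\ll1+\int_1^\infty\min(1,h/Y^2)\,dY\ll\sqrt h.\qquad∎$$

### 6.4 Proof of Theorem C for simple Jacobians

The columns $\mathbf e_1,\mathbf e_2$ of the identity matrix are periods. They satisfy
$$y_i\le\tfrac43|\mathbf e_i|^{-2},\tag{16}$$
since the Hermitian form has matrix $(\operatorname{Im}\tau)^{-1}$.

If $K$ is a field, then Proposition 6 applies by (11), and so $\mathbb E(y_1+y_2)=o(h)$. Now (2) and (7) give
$$\mathfrak b\ge(10-4\sqrt5-o(1))\,h .$$
Since $10-4\sqrt5>1.05$ and $40\sqrt5<90$, both inequalities of Theorem C follow. All estimates used so far are effective. ∎

## 7. The case $K=K_1\times K_2$

Let $\Lambda_i=\Lambda\cap K_i$, and let $E_i\subset A$ be the corresponding elliptic curves. The polarization has the same degree $N$ on both. We have $N\ge2$, because $A$ is a Jacobian.

The projections of $\Lambda$ are $N^{-1}\Lambda_i$. The quotient $\Lambda/(\Lambda_1\oplus\Lambda_2)$ is the graph of an isomorphism $N^{-1}\Lambda_1/\Lambda_1\to N^{-1}\Lambda_2/\Lambda_2$.

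On $\Lambda_i$ put $\|v\|^2=|v|^2/N$. For this norm $\Lambda_i$ has covolume 1, and the least value of $\|v\|^2$ for $v\neq0$ is $1/y(E_i)$.

The isogeny $E_1\times E_2\to A$ has degree $N^2$, so $h(E_1)+h(E_2)\le h+\log N$. By (1), $12h(E_i)=\mathbb E\big(2\pi y(E_i)-6\log y(E_i)\big)+O(1)$. Hence
$$2\pi\,\mathbb E\big(y(E_1)+y(E_2)\big)\le(12+o(1))(h+\log N).\tag{17}$$

A period outside $K^\times$ lies in $\Lambda_1$ or $\Lambda_2$. The periods $\mathbf e_1,\mathbf e_2$ are independent over $\mathbb C$, so they do not lie in the same $\Lambda_i$. Thus (16) and (17) give
$$2\pi\,\mathbb E(y_1+y_2)\le\big(16/N+o(1)\big)h+O(\mathbb E\,\eta).\tag{18}$$

Number the factors so that $d=|\operatorname{disc}\operatorname{End}E_2|\ge|\operatorname{disc}\operatorname{End}E_1|$. The order $\mathcal O$ contains $N(\operatorname{End}E_1\times\operatorname{End}E_2)$, so $D\le N^8d^2$. Write $T=T_1\times T_2$, and let $\chi_2$ be the character of $K_2$.

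The next lemma is a version of the Eisenstein part of Duke's theorem.

**Lemma 10.** *Let $n\ge1$ and $v_0\in\Lambda_2$. Let $\phi\ge0$ be either $e^{-\xi}$ or a smooth function of compact support in $(0,\infty)$. For all $U>0$,*
$$\mathbb E_{T_2}\sum_{0\ne v\in t(v_0+n\Lambda_2)}\phi\big(\|v\|^2/U\big)\le O\Big(\frac U{n^2}\int_0^\infty\phi\Big)+O_\phi\big(n^2U^{3/4}d^{-1/40}\big).$$

*Proof.* Write $\|v\|^2=2f(v)/\sqrt d$, with $f$ a primitive form of discriminant $-d$. As in (8), the mean number of $v$ with $f(v)=m$ is $\ll d^{-1/2}L(1,\chi_2)^{-1}\rho_2(m)$. Here $\rho_2$ is formed from the local densities of the coset.

Let $\Sigma$ be the set of primes dividing $2dn$. A subscript $\Sigma$ denotes the product over these primes, and a superscript denotes their omission. The density at $\Sigma$ is invariant under the squares of the units congruent to 1 modulo $n$. Expand it in the characters $\omega$ of $\mathbb Z_\Sigma^\times$ that are trivial on these squares. There are $O(n2^{|\Sigma|})$ of them. We get
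$$\sum_m\frac{\rho_2(m)}{m^s}=L_\Sigma(1,\chi_2)\,\zeta_\Sigma(1)\sum_\omega L^\Sigma(s,\omega)\,L^\Sigma(s,\omega\chi_2)\,Z(s,\omega),$$
where
$$|Z(s,\omega)|\le\int_{v_0+n\Lambda_{2,\Sigma}}|f(v)|_\Sigma^{\operatorname{Re}s-1}\,dv .$$

By (F), $\operatorname{vol}\{p^i\mid f\}\le2p^{-i/2}$. So $Z$ is holomorphic and bounded by $O(1)^{|\Sigma|}$ on $\operatorname{Re}s\ge3/4$. Also $|Z(1,\omega)|\le n^{-2}$. The only pole of the series in this region is at $s=1$. It comes from $\omega\in\{1,\chi_2\}$, and its residue is at most $2L(1,\chi_2)n^{-2}$.

At odd primes not dividing $n$, the character $\omega$ is at most quadratic. If such a prime ramifies in $K_2$, then exactly one of $\omega$ and $\omega\chi_2$ ramifies there. Any other such prime in $\Sigma$ has its square dividing $d$. Hence the product of the two conductors is $O(n^2d)$.

Burgess's bound $L(\frac12+it,\omega)\ll_\epsilon(1+|t|)\operatorname{cond}(\omega)^{3/16+\epsilon}$ [IK, Chapter 12] gives, by convexity, the exponent $3/32+\epsilon$ on the line $\operatorname{Re}s=3/4$. Apply Mellin inversion and move the contour to that line. The pole gives the first term of the lemma. The integral is
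$$\ll_{\phi,\epsilon}L(1,\chi_2)^{-1}\,d^{-1/2}\,(U\sqrt d)^{3/4}\,n\,(n^2d)^{3/32+\epsilon}.$$
Siegel's bound $L(1,\chi_2)\gg_\epsilon d^{-\epsilon}$ completes the proof. ∎

**Lemma 11.** $\mathbb E\,\eta=o(h)$.

*Proof.* A nonzero $X\in\mathfrak t\cap K_i$ maps $N^{-1}\Lambda_i$ into $\Lambda_i$, so $|X|\ge N$. If $N\ge Q^{100}$, then Proposition 6 applies, by (11).

Otherwise $N<D^{1/500}$, and so $d\ge D^{1/3}$ and $N^4\le d^{1/40}$. By (7) and (17), $\mathbb E\,y(E_1)\ll h$.

Suppose $\eta\ge Y\ge1$. Then there is a period $(v_1+v_2)/N$ with $0\ne v_i\in\Lambda_i$ and $\|v_i\|^2\le U=N/Y$. There are $O(Uy(E_1))$ choices of $v_1$, and each determines $v_2$ modulo $N\Lambda_2$. Apply Lemma 10 on each $T_2(\mathbb A_f)$-orbit, with $n=N$ and $\phi=e^{-\xi}$. This gives
$$\mathbb P(\eta\ge Y)\ll Uh\big(UN^{-2}+N^2U^{3/4}d^{-1/40}\big)\ll hY^{-7/4}.$$
Hence $\mathbb E\,\eta\ll h^{4/7}$. ∎

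**Lemma 12.** *If $N<400$, then $\mathbb E\log^+(1/x)=o(h)$.*

*Proof.* Fix a small $\epsilon>0$, and consider a conjugate with $x<\epsilon$. In the notation of (5) we have $t_i\in N^{-1}\mathbb Z$ and $x+4t_1t_2\ge0$. So $t_1t_2\ge0$.

Suppose first that $t_1t_2=0$, say $t_2=0$. After changing $(a,b)$ by $\mathrm{SL}_2(\mathbb Z)$, we may assume $b_2=0$. Then
$$x=|a_2|^2|b_1|^2\ge\frac1{y(E_1)y(E_2)}.$$
By (17) and the concavity of the logarithm, such conjugates contribute $O(\log h)$ to the mean.

Otherwise $t_i=k_i/N$, with positive integers $k_i$ and $k_1+k_2=N$. Write the real linear map with $a_1\mapsto a_2$ and $b_1\mapsto b_2$ as $\xi\mapsto\alpha\xi+\beta\bar\xi$. Then
$$x=4t_1^2|\beta|^2,\qquad|\alpha|^2-|\beta|^2=k_2/k_1 .$$
So this map multiplies squared lengths by $(k_2/k_1)(1+O(\sqrt\epsilon))$.

The lattice $\mathbb Za_1+\mathbb Zb_1$ has index $k_1$ in $N^{-1}\Lambda_1$. It therefore contains $k_1v_1/N$, where $v_1$ is a shortest vector of $\Lambda_1$. The image of this vector is $v_2/N$, where $v_2\in\Lambda_2$ and
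$$\|v_2\|^2=U(1+O(\sqrt\epsilon)),\qquad U=k_1k_2/y(E_1)\ll1 .$$

For fixed $k_1$, the number $U$ is constant on each $T_2(\mathbb A_f)$-orbit. Apply Lemma 10 with $n=1$ and a bump function of width $O(\sqrt\epsilon)$ at 1. Since $d\to\infty$, these conjugates have proportion $O(\sqrt\epsilon)+o(1)$. By (7),
$$\mathbb E\log^+(1/x)\le\log(1/\epsilon)+O(\log h)+\big(O(\sqrt\epsilon)+o(1)\big)h .$$
Since $\epsilon$ is arbitrary, the lemma follows. ∎

**End of the proof of Theorem C.** Insert (18) and Lemma 11 into (2). If $N\ge400$, then (7) gives
$$\mathfrak b\ge\big(10-\tfrac1{25}-4\sqrt5-o(1)\big)h,$$
and the constant exceeds $1.01$. If $2\le N<400$, then Lemma 12 gives
$$\mathfrak b\ge(10-8-o(1))\,h .$$
So $h\le\mathfrak b$ for large $D$, and then $\log D\le90\,\mathfrak b$ by (7). The finitely many remaining curves are absorbed into $c_1$. This proves Theorem C, and with it Theorem A. ∎
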